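\documentclass[reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath,enumerate}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\He}{\operatorname{He}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Trajectories of zeros under the heat flow]{Trajectories of the zeros of random polynomials under the heat flow}
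\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hall, Ho, Jalowy and Kabluchko found the limiting zero distribution, at a fixed time, of a random polynomial with independent coefficients evolving under the heat flow. Under the same hypotheses we determine the motion of every individual zero, for all times. Almost surely, all trajectories of zeros are uniformly close to generalized characteristics of a Hamilton--Jacobi equation. Although the Hamiltonian is not convex, these characteristics are unique forward in time from any positive starting time, and the empirical measure of the trajectories has a deterministic limit in path space. This proves the conjecture of those authors on the motion of individual zeros and solves their problem of constructing transport maps after singularities have formed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

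Let $P$ be a polynomial of degree $n$. While they are simple, the zeros of $\exp\{-\frac t{2n}\partial_z^2\}P$ move according to
\begin{equation}\label{eq:ODE}
\dot z_j=\frac1n\sum_{k\ne j}\frac1{z_j-z_k}.
\end{equation}
Hall and Ho \cite{HH} predicted that, for large $n$ and small $t$, a zero starting at $w$ travels along the line $T_t(w)=w+tm_0(w)$, where $m_0$ is the Stieltjes transform of the initial zero distribution $\nu_0$. In particular, the zero distribution at time $t$ should be $(T_t)_\#\nu_0$.

Hall, Ho, Jalowy and Kabluchko \cite{HHJK} studied this problem for the random polynomials with independent coefficients of \cite{KZ}. Their main theorem says that, for each fixed $t$, the zero distribution converges in probability to a measure $\nu_t$ with an explicit logarithmic potential. Under a smoothness assumption they also proved $\nu_t=(T_t)_\#\nu_0$ before a critical time $t_{\mathrm{sing}}$. They conjectured that each zero follows $T_t$ until that time \cite[Conjecture 3.7]{HHJK}. They also asked for transport maps reflecting the motion of the zeros at later times, when mass gathers on curves \cite[Open Problem 3.8]{HHJK}.

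The distribution at a fixed time has since been determined for Gaussian matrix models by Assiotis \cite{As}, for independent roots by Jalowy \cite{Ja}, for polynomial powers in \cite{HJK}, and for elliptic initial laws by Vu \cite{Vu}. Hall and Vu \cite{HV} treat arbitrary polynomials with Lipschitz $m_0$, proving convergence for all times and the push-forward formula for small times; see also \cite{Ch}. As stressed in \cite[Remark 1.8]{HV}, a push-forward formula does not imply that individual zeros follow the map. The closest earlier result on individual zeros that we know is \cite[Theorem 1.3]{GAF}. It concerns the Gaussian analytic function, at times when the limiting distribution is a multiple of Lebesgue measure.

We extend the main theorem of \cite{HHJK} from fixed-time distributions to trajectories, without any additional hypothesis. The results are as follows.
\begin{itemize}
\item Almost surely, every zero stays within $o(1)$ of a generalized characteristic of the limiting potential, on every bounded time interval.
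\item From any positive time on, the characteristics form a continuous flow. A characteristic caught in a singularity moves with the mean of two incoming velocities.
\item The empirical measure of the trajectories converges almost surely, and the flow transports $\nu_s$ to $\nu_t$. The limiting trajectory is a function of its starting point if and only if $\nu_0$ charges no circle.
\item Conjecture 3.7 of \cite{HHJK} holds, as does the description of the motion for Littlewood--Offord polynomials conjectured in \cite[Section 4.2]{HHJK}.
\end{itemize}

To follow a zero, we write the polynomial near it as a superposition of plane waves $e^{n(pz-tp^2/2)}$. Randomness ensures that these waves do not cancel too much. At most times their frequencies $p$ form at most four clusters, and a zero cannot outrun the convex hull of the clusters. The delicate point is to show that a zero is not dragged along by a junction of three singular curves.

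Generalized characteristics go back to Filippov's theory of discontinuous differential equations and to \cite{Da,AlC}. Their uniqueness has been studied for convex Hamiltonians; see \cite{CC,KS}. Here the Hamiltonian is $\frac12\Re p^2$, and we rely instead on a monotonicity property of the variational formula of \cite{HHJK}.

Section \ref{sec:main} contains the main theorem, Section \ref{sec:flow} the results on transport, and Section \ref{sec:ex} examples. The main theorem is proved in Section \ref{sec:proof} and the remaining statements in Section \ref{sec:char}.

\section{Main results}\label{sec:main}

\subsection{The model}
Let
\[
P_n(z)=\sum_{k=0}^n\xi_ka_{k;n}z^k,\qquad P_n(z;t)=\exp\Big\{-\frac t{2n}\partial_z^2\Big\}P_n(z).
\]
Throughout, we make the two assumptions of \cite[Theorem 2.6]{HHJK}.
\begin{itemize}
\item[(A1)] The $\xi_k$ are i.i.d., complex, not a.s.\ constant, and $\E\log(1+|\xi_0|)<\infty$.
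\item[(A2)] The $a_{k;n}\in\C$ are deterministic and $\max_{k\le n}|\frac1n\log|a_{k;n}|-g(k/n)|\to0$, where $g:[0,1]\to\R$ is continuous and concave with $g_-'(1)>-\infty$.
\end{itemize}
By \cite{KZ}, the limiting zero distribution $\nu_0$ of $P_n$ is the law of
\begin{equation}\label{eq:label}
w(\alpha,\theta)=e^{-g'(\alpha)+\ii\theta},\qquad(\alpha,\theta)\text{ uniform on }(0,1)\times[0,2\pi).
\end{equation}

Let $\alpha\in[0,1]$, $z\in\C$ and $t\ge0$, with $z\ne0$ if $t=0$. Define $w=w_\alpha(z,t)$, $p=p_\alpha(z,t)$ and $S=S_\alpha(z,t)$ by
\[
z=w+tp,\qquad wp=\alpha,\qquad|tp|\le|w|,\qquad S=w-tp .
\]
Then $S^2=z^2-4t\alpha$. The solution is unique unless $z$ is real and $z^2<4t\alpha$. In that case there are two conjugate solutions, which are the limits from the two half-planes. With $0\log0=0$, put
\[
h(\alpha,z,t)=\alpha\log|w|+\tfrac t2\Re p^2,\qquad f(\alpha,z,t)=g(\alpha)+h(\alpha,z,t).
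\]
The function $h$ is $\alpha$ times the logarithmic potential of the semicircle law of variance $\alpha t$.

\begin{theorem}[{\cite[Theorem 2.6]{HHJK}}; \cite{KZ} for $t=0$]\label{thm:old}
For each $t\ge0$, the empirical zero distribution of $P_n(\cdot\,;t)$ converges in probability to the compactly supported probability measure $\nu_t$ whose logarithmic potential is $U_t(z)=\max_{\alpha\in[0,1]}f(\alpha,z,t)-g(1)$.
\end{theorem}

\subsection{Generalized characteristics}
Direct calculation gives
\begin{equation}\label{eq:dh}
dh=\log|w|\,d\alpha+\Re\big(p\,dz-\tfrac12p^2\,dt\big),\qquad|p|\le\min\{t^{-1/2},2/|z|\}.
\end{equation}
The first formula holds on the closed upper and lower half-planes, with the respective boundary values. Let $A(z,t)$ be the set of maximizers of $f(\cdot,z,t)$, and put
\[
\cP(z,t)=\{p_\alpha(z,t):\alpha\in A(z,t)\},
\]
including both values of $p_\alpha$ when there are two. The sets $A$ and $\cP$ are compact and depend upper semicontinuously on $(z,t)$.

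The derivative of $h$ in a spatial direction $v$ is the maximum of $\Re(pv)$ over the values $p$ of $p_\alpha$. For $\alpha\in A(z,t)$, the function $f(\alpha,\cdot,t)-g(1)$ touches $U_t$ from below at $z$. Hence
\begin{equation}\label{eq:touch}
\cP(z,t)=\{2\partial_zU_t(z)\}\quad\text{wherever $U_t$ is differentiable.}
\end{equation}
Thus $\cP$ is a set-valued version of the Stieltjes transform $m_t=2\partial_zU_t$ of $\nu_t$.

\begin{definition}
A \emph{(generalized) characteristic} on $[s,\infty)$, $s\ge0$, is a locally absolutely continuous curve $\gamma$ with $\dot\gamma(t)\in\conv\cP(\gamma(t),t)$ for almost every $t$. We write $\mathcal G$ for the set of characteristics on $[0,\infty)$.
\end{definition}

By \eqref{eq:dh}, $|\gamma(t)-\gamma(t')|\le2|\sqrt t-\sqrt{t'}|$. A differential inclusion whose right side is bounded and upper semicontinuous, with nonempty compact convex values, has solutions, and uniform limits of solutions are solutions \cite[Sections 1.4 and 2.1]{AuC}. So a characteristic starts from every $(z,s)\ne(0,0)$, and those starting at time $s$ in a compact set form a compact family.

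\subsection{Every zero follows a characteristic}
A \emph{root path} of $P_n$ is a continuous curve $z:[0,\infty)\to\C$ with $P_n(z(t);t)=0$ for all $t$. At a collision of zeros it may continue along any branch. Let $\mathcal Z_n$ be the set of all root paths.

\begin{theorem}[Main Theorem]\label{thm:main}
Assume \textup{(A1)} and \textup{(A2)}. Almost surely, for every $T<\infty$,
\begin{equation}\label{eq:main}
\lim_{n\to\infty}\ \sup_{z\in\mathcal Z_n}\ \inf_{\gamma\in\mathcal G}\ \max_{0\le t\le T}|z(t)-\gamma(t)|=0 .
\end{equation}
Moreover, almost surely, the empirical zero distribution of $P_n(\cdot\,;t)$ converges weakly to $\nu_t$ for all $t>0$.
\end{theorem}

\begin{remark}
The theorem applies along any fixed ray of complex times. Indeed, $P_n(e^{\ii\phi/2}z;e^{\ii\phi}t)$ is the heat evolution of the model with weights $a_{k;n}e^{\ii k\phi/2}$. We make no claim about the rate of convergence in \eqref{eq:main}.
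\end{remark}

\section{Transport maps and push-forward theorems for all times}\label{sec:flow}

The next theorem shows that the curves in \eqref{eq:main} are determined by their initial data.

\begin{theorem}\label{thm:unique}
Let $g$ be as in \textup{(A2)}.
\begin{enumerate}[(a)]
\item Along any characteristic, for almost every $t$, the set $\cP(\gamma(t),t)$ has one or two elements and $\dot\gamma(t)$ is their mean.
\item For every $s>0$ and $z\in\C$ there is exactly one characteristic $t\mapsto\Phi_{s,t}(z)$ on $[s,\infty)$ starting at $z$.
\item If $\Re w^2<0$, exactly one $\gamma\in\mathcal G$ starts at $w$. If $\Re w^2>0$, then for each $\alpha\in A(w,0)$ exactly one $\gamma\in\mathcal G$ equals $w+t\alpha/w$ for small $t$, and no other $\gamma\in\mathcal G$ starts at $w$.
\end{enumerate}
\end{theorem}

By compactness the flow $\Phi$ is continuous. Now let $g$ be differentiable at $\alpha\in(0,1)$, let $\cos2\theta\ne0$, and put $w=w(\alpha,\theta)$. Define $\Gamma(\alpha,\theta)\in\mathcal G$ as the characteristic starting at $w$, with initial velocity $\alpha/w$ if $\cos2\theta>0$. The map $\Gamma$ is defined almost everywhere and, again by compactness, continuous on its domain.

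The heat flow preserves the degree $d_n$ and the leading coefficient of $P_n$. Hence the zeros, counted with multiplicity, can be arranged into root paths $z_1,\dots,z_{d_n}$.

\begin{theorem}\label{thm:paths}
Assume \textup{(A1)} and \textup{(A2)}. The following statements hold almost surely.
\begin{enumerate}[(a)]
\item For any such arrangements, $d_n^{-1}\sum_j\delta_{z_j(\cdot)}$ converges weakly on $C([0,\infty),\C)$ to the law of $\Gamma(\alpha,\theta)$, where $(\alpha,\theta)$ is uniform. The time-$t$ marginal of this law is $\nu_t$ for every $t\ge0$.
\item For $0<s\le T$ we have $\nu_T=(\Phi_{s,T})_\#\nu_s$ and
\[
\sup_{z\in\mathcal Z_n}\ \max_{s\le t\le T}|z(t)-\Phi_{s,t}(z(s))|\longrightarrow0 .
\]
\item Suppose that $\nu_0$ charges no circle. Then each $w$ with $\Re w^2\ne0$ is the starting point of a unique characteristic $t\mapsto\tilde T_t(w)$, and
\[
\nu_t=(\tilde T_t)_\#\nu_0\qquad\text{for all }t\ge0.
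\]
For all $\eps,T>0$, we have $\max_{t\le T}|z(t)-\tilde T_t(z(0))|\to0$ uniformly over the root paths with $|\Re z(0)^2|\ge\eps$.
\item If $\nu_0$ charges a circle, then the limiting trajectory in \textup{(a)} is not a function of its starting point.
\end{enumerate}
\end{theorem}

Parts (c) and (d) answer \cite[Open Problem 3.8]{HHJK}. In case (d), the role of the transport map is taken by $\Gamma$, which acts on the labels $(\alpha,\theta)$.

\section{Examples}\label{sec:ex}

\subsection{Before the critical time}
Condition (A3) of \cite{HHJK} requires that $g$ be smooth with $g''<0$ on $(0,1)$ and that $\alpha e^{g'(\alpha)}\to0$ as $\alpha\downarrow0$. Under this condition $m_0$ is continuous. The time $t_{\mathrm{sing}}$ is the reciprocal of the supremum of $|\frac d{dr}m_0(r)|$ over $e^{-g'(0)}<r<e^{-g'(1)}$. The following proves \cite[Conjecture 3.7]{HHJK}.

\begin{corollary}\label{cor:lines}
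Under \textup{(A1)--(A3)}, almost surely,
\[
\sup_{z\in\mathcal Z_n}\ \max_{0\le t\le t_{\mathrm{sing}}}\big|z(t)-z(0)-t\,m_0(z(0))\big|\longrightarrow0 .
\]
\end{corollary}

\subsection{Weyl and Littlewood--Offord polynomials}
Let $g(\alpha)=-\beta(\alpha\log\alpha-\alpha)$ with $\beta\ge1/2$. The Weyl polynomials have $\beta=1/2$. For $w\ne0$ put $\alpha(w)=\min\{|w|^{1/\beta},1\}$ and $t(w)=|w|^2/\alpha(w)$. Set $\tilde T_t(0)=0$ and
\[
\tilde T_t(w)=\begin{cases}w+t\alpha(w)/w,&t\le t(w),\\ 2(\Re w)\sqrt{t/t(w)},&t\ge t(w).\end{cases}
\]
These maps were proposed in \cite[Sections 4.1 and 4.2]{HHJK}.

\begin{corollary}\label{cor:LO}
For these profiles, almost surely, $\sup_{z\in\mathcal Z_n}\max_{t\le T}|z(t)-\tilde T_t(z(0))|\to0$ for every $T$.
\end{corollary}

\subsection{Kac polynomials}
Here $g=0$ and $\nu_0$ is uniform on the unit circle. Zeros starting near $e^{\ii\theta}$ with $\cos2\theta<0$ share a single limiting trajectory. If $\cos2\theta>0$, they fan out with initial velocities $\alpha e^{-\ii\theta}$, where $\alpha$ is uniform on $[0,1]$. From any positive time on, their motion is given by $\Phi$.

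\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Fix an integer $T\ge2$; we prove \eqref{eq:main} on $[0,T-1]$. Positive constants $c,C$ may depend on $T$ and on the model, and $n$ is always large. Put $b_k=\xi_ka_{k;n}$ and
\[
H_k(z,t)=e^{-\frac t{2n}\partial_z^2}z^k=(t/n)^{k/2}\He_k\big(z\sqrt{n/t}\big),
\]
where $\He_k$ is the monic Hermite polynomial. Then $P_n(z;t)=\sum b_kH_k(z,t)$. Define
\[
W_n(z,t)=\max_{0\le k\le n}\Big\{\frac1n\log|b_k|+h(k/n,z,t)\Big\}.
\]
The index $\alpha=k/n$ is \emph{active} at $(z,t)$ if its term is within $n^{-1/5}$ of this maximum. Let $\cP_n(z,t)$ be the set of all values $p_\alpha(z,t)$ with $\alpha$ active.

Put $d=\lceil\log^2n\rceil$. By (A1) and the Borel--Cantelli lemma, almost surely $\max_{k\le n}\log^+|\xi_k|=o(n)$, and every $d$ consecutive indices up to $n$ include one with $|\xi_k|\ge c$. Hence, whenever $(z_n,t_n)\to(z,t)$ with $t>0$,
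\begin{equation}\label{eq:limit}
W_n(z_n,t_n)\to U_t(z)+g(1),\qquad\max_{p\in\cP_n(z_n,t_n)}\dist(p,\cP(z,t))\to0 .
\end{equation}

We record two elementary facts. First, $tp=\kappa\bar w$ with $\kappa\in[0,1]$, so that
\begin{equation}\label{eq:kappa}
\Re z=(1+\kappa)\Re w,\qquad\Im z=(1-\kappa)\Im w .
\end{equation}
Second, let $Q$ be the closed first quadrant, and take boundary values from above. For $z\in Q$ we have $S\in Q$, so any two such values satisfy
\begin{equation}\label{eq:holder}
|S-S'|^2\le|S^2-S'^2|.
\end{equation}
Since $p=(z-S)/(2t)$, this is a H\"older estimate for $p$ in $(\alpha,z,t)$. The maps $z\mapsto\bar z$ and $z\mapsto-z$ preserve $h$ and act in the same way on $p$, which takes care of the other quadrants.

\subsection{A lower bound near every point}
For a base point $(z_0,t_0)$ put
\[
\ell_0=\max\{\sqrt{t_0},|z_0|/2\},\qquad
u(\zeta,\tau)=n^{-2}e^{-nW_n(z_0,t_0)}P_n\Big(z_0+\frac\zeta n;\,t_0+\frac\tau n\Big).
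\]

\begin{proposition}\label{prop:lower}
Almost surely, for all large $n$, all $z_0\in\C$ and all $t_0\in[n^{-4},T]$, we have $|u|\ge e^{-\log^4n}$ somewhere in $\{|\zeta|\le\ell_0\}\times[-\ell_0^2,\ell_0^2]$.
\end{proposition}

The proof combines an inequality of Tur\'an type with a symmetrization familiar from Littlewood--Offord theory.

\begin{proof}
Choose a net of points $z$ with $|\Im z|\ge n^{-11}(1+|z|)$ such that every $z_0$ is within $n^{-10}(1+|z_0|)$ of the net. We can arrange that at most $n^C$ net points satisfy $|z|\le e^{n^2}$. Fix a net point $z$ and a time $t\in n^{-10}\mathbb Z\cap(0,T]$. Let $\|\cdot\|$ be the supremum norm on the disk of radius $r=n^{-13}(1+|z|)$ about $z$. Since $H_k=H_k(\cdot,t)$ has real zeros, $\|H_k\|\le2|H_k(z)|$.

\emph{Step 1: one term.} We claim that
\begin{equation}\label{eq:hermite}
\log|H_k(z)|\ge nh(k/n,z,t)-C\log^2n .
\end{equation}
The zeros of $\He_k$ lie in $[-2\sqrt k,2\sqrt k]$. The function $y=e^{-x^2/4}\He_k(x)$ solves $y''+qy=0$ with $q=k+\frac12-\frac{x^2}4$. On this interval its Pr\"ufer angle, defined by $\tan\theta=\sqrt q\,y/y'$, satisfies $|\theta'-\sqrt q|\le|q'|/(4q)$. So the number of zeros in any subinterval $I$ is $\frac1\pi\int_I\sqrt{k-x^2/4}\,dx+O(\log n)$. Rescaling and integrating by parts, we get
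\[
\big|\log|H_k(z)|-nh(k/n,z,t)\big|\le C\log n\int_{-2\sqrt T}^{2\sqrt T}\frac{dx}{|z-x|}\le C\log^2n .
\]

\emph{Step 2: few terms.} If $I\subset\{0,\dots,n\}$ has at most $d$ elements, then for any coefficients $c_j$,
\begin{equation}\label{eq:turan}
\max_{k\in I}|c_kH_k(z)|\le G\,\Big\|\sum_{j\in I}c_jH_j\Big\|,\qquad G=n^{Cd}.
\end{equation}
Indeed, the operator $\mathcal L=z\partial_z-\frac tn\partial_z^2$ satisfies $\mathcal LH_j=jH_j$. So $\prod_{j\in I\setminus\{k\}}(\mathcal L-j)$ maps the sum to a nonzero integer multiple of $c_kH_k$. By Cauchy's estimates on disks whose radii decrease in steps of $r/d$, each factor increases the norm by at most $n^C$.

\emph{Step 3: all terms.} Fix $k$ and condition on $\xi_k$. Put $Y_j=|b_jH_j(z)|$, assume $Y_k>0$, and let $\lambda=Y_k/(4nG)$. Set $\mu=\sum_{j\ne k}\P(Y_j>\lambda)$.

Suppose $\mu\le d/10$. By Chernoff's bound, with probability at least $1-e^{-cd}$, at most $d$ indices have $Y_j>\lambda$. Then \eqref{eq:turan} gives $\|P_n(\cdot\,;t)\|\ge Y_k/G-2n\lambda=Y_k/(2G)$.

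Suppose $\mu>d/10$. The support of $\xi_0$ contains two points, so there is $c_0>0$ with $\P(|\xi_0-x|\ge c_0|x|)\ge c_0$ for all $x\in\C$. Let $(\xi_j')$ be an independent copy of $(\xi_j)$. The independent events
\[
|(\xi_j-\xi_j')a_{j;n}H_j(z)|>c_0\lambda,\qquad j\ne k,
\]
have probabilities summing to at least $c_0\mu$. With probability at least $1-e^{-cd}$, at least $d'=\lfloor c_0d/20\rfloor$ of them occur. Condition on the unordered pairs $\{\xi_j,\xi_j'\}$, select the first $d'$ such indices, and condition on $\xi_j$ for all other $j$. There remain $2^{d'}$ equally likely polynomials. By \eqref{eq:turan} their mutual distances exceed $c_0\lambda/G$, so at most one of them has norm at most $c_0\lambda/(2G)$.

A union bound and the Borel--Cantelli lemma now show that, almost surely for large $n$,
\begin{equation}\label{eq:netbound}
\|P_n(\cdot\,;t)\|\ge e^{-C\log^3n}\max_kY_k
\end{equation}
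for all our times $t$ and all net points with $|z|\le e^{n^2}$. If $|z|>e^{n^2}$, then $|H_k(z)|$ is comparable to $|z|^k$. All $|b_k|$ are at most $e^{Cn}$, and one of the last $d$ is at least $e^{-Cn}$. So the terms with $k\le n-d$ are at most $e^{-n^2/2}\max Y_k$, and \eqref{eq:netbound} follows directly from \eqref{eq:turan}.

Finally, combine \eqref{eq:hermite} and \eqref{eq:netbound} at the net point and time nearest to $(z_0,t_0)$. By \eqref{eq:dh}, this displacement changes $nW_n$ by $o(1)$.
\end{proof}

From now on we fix a realization for which \eqref{eq:limit} and Proposition \ref{prop:lower} hold. The rest of the proof is deterministic.

\subsection{Plane waves}
Put $L=\log^{66}n$. Let $z^\flat=\Re z$ if $|\Im z|\le n^{-1/4}$, and $z^\flat=z$ otherwise.

\begin{lemma}\label{lem:waves}
For $t_0>0$ there is a complex measure $\sigma$ on $\{|p|\le1/\ell_0\}$, of total variation at most $1$, such that
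\begin{equation}\label{eq:waves}
u(\zeta,\tau)=\int e^{p\zeta-p^2\tau/2}\,\sigma(dp).
\end{equation}
If $t_0\in[1/L,T]$ and $|z_0|\le L^2$, then the complement of the $2n^{-1/10}$-neighborhood of $\cP_n(z_0^\flat,t_0)$ has $|\sigma|$-measure at most $e^{-\sqrt n}$.
\end{lemma}

\begin{proof}
The term $k=0$ gives an atom at $0$. For $k\ge1$ put $\alpha=k/n$ and $p_*=p_\alpha(z_0,t_0)$. The generating function of the Hermite polynomials gives
\[
H_k(z,t)=\frac{k!}{n^k}\oint_{|p|=|p_*|}p^{-k}e^{n(pz-tp^2/2)}\frac{dp}{2\pi\ii p}.
\]
At $(z_0,t_0)$, the modulus of $k!(np)^{-k}e^{n(pz-tp^2/2)}$ equals $k!(e/k)^ke^{nh(\alpha,z_0,t_0)-n\Theta(p)}$, where
\[
\Theta(p)=\Re\big[(p_*-p)z_0-\tfrac{t_0}2(p_*^2-p^2)\big].
\]
Insert $z_0=\alpha/p_*+t_0p_*$, and then use $|p|=|p_*|\le t_0^{-1/2}$ and \eqref{eq:kappa}. This yields
\begin{align*}
\Theta(p)&=\frac{|p-p_*|^2}{2|p_*|^2}\Big(\alpha-t_0|p_*|^2+\frac{t_0}2|p-\bar p_*|^2\Big)\\
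&\ge\frac{|p-p_*|^2}2\Big(\sqrt{t_0}\,|\Im z_0|+\frac{t_0^2}2|p-\bar p_*|^2\Big)\ge0 .
\end{align*}
Since $k!(e/k)^k\le3\sqrt n$, summing over $k$ proves the first claim.

Up to mass $e^{-\sqrt n}$, the measure comes from pairs $(k,p)$ such that $\Theta(p)\le n^{-1/2}$ and the $k$-th term in $W_n(z_0,t_0)$ is within $n^{-1/2}$ of the maximum. By \eqref{eq:dh}, such an index is active at $(z_0^\flat,t_0)$. By the bound on $\Theta$, either $|p-p_*|\le n^{-1/10}$, or both $|p-\bar p_*|\le n^{-1/10}$ and $|\Im z_0|\le n^{-1/4}$. By \eqref{eq:holder}, $p_*$ is within $n^{-1/8+o(1)}$ of a value of $p_\alpha(z_0^\flat,t_0)$. If $z_0^\flat$ is real, the same holds for $\bar p_*$. This proves the second claim.
\end{proof}

\subsection{A speed limit}

\begin{lemma}\label{lem:slow}
Let $B(\zeta,\tau)$ be of the form \eqref{eq:waves} for a measure on $\{|p|\le1\}$ of total variation at most $1$. Suppose that $|B|\ge e^{-N}$ somewhere in $\{|\zeta|\le1\}\times[-1,1]$, where $N\ge2$. Then the following hold for $\tau,\tau'\in[-1,1]$, with absolute constants.
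\begin{enumerate}[(a)]
\item We have $\max_{|\zeta|\le1}|B(\zeta,\tau)|\ge e^{-CN^2}$. There are at most $CN^2$ zeros $\zeta_l$ of $B(\cdot,\tau)$ in $\{|\zeta|\le5\}$. Moreover $B(\zeta,\tau)=e^{\varphi(\zeta)}\prod_l(\zeta-\zeta_l)$, where $|\Re\varphi|,|\varphi'|,|\varphi''|\le CN^2$ on $\{|\zeta|\le4\}$.
\item Let $0<|\tau-\tau'|\le cN^{-8}$ and $|\zeta_0|\le1$. Then some circle about $\zeta_0$, of radius at most $CN^4|\tau-\tau'|^{1/2}\le1$, meets no zero of $B$ at any time between $\tau$ and $\tau'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Denote the maximum by $\eps$. Then $|\partial_\zeta^jB(0,\tau)|\le\min\{2,j!\,\eps\}$. Let $(\zeta_*,\tau_*)$ be a point of the box where $|B|\ge e^{-N}$. Expand $e^{p\zeta_*-p^2(\tau_*-\tau)/2}=\sum c_jp^j$, where $|c_j|\le e^62^{-j}$. Then $B(\zeta_*,\tau_*)=\sum c_j\partial_\zeta^jB(0,\tau)$, and splitting this sum at $j=CN$ gives $\eps\ge e^{-CN^2}$. Since $|B|\le e^{|\zeta|+1}$, Jensen's formula bounds the number of zeros. The maximum principle on $\{|\zeta|\le6\}$ gives $\Re\varphi\le7$, while $\Re\varphi\ge-CN^2$ at a point of the unit disk. Harnack's inequality completes the proof.

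(b) The equation $\partial_\tau B=-\frac12\partial_\zeta^2B$ rules out an analytic curve of multiple zeros, as one sees by comparing orders of vanishing. So multiple zeros are isolated in $(\zeta,\tau)$. Simple zeros in $\{|\zeta|<4\}$ obey $\dot\zeta_l=\sum_{j\ne l}(\zeta_l-\zeta_j)^{-1}+\varphi'(\zeta_l)$. For real $\chi\in C_c^2(\{|\zeta|<4\})$, the usual symmetrization in $j,l$ therefore gives
\[
\Big|\frac d{d\tau}\sum_l\chi(\zeta_l)\Big|\le CN^4\|\chi\|_{C^2}.
\]
Let $r=C_1N^2|\tau-\tau'|^{1/2}$. For some $1\le j\le CN^2$, the annulus $\{||\zeta-\zeta_0|-2jr|<r\}$ has no zeros at time $\tau$. Take $\chi\ge0$ supported in it, equal to $1$ on its middle circle, with $\|\chi\|_{C^2}\le Cr^{-2}$. If $C_1$ is large, $\sum\chi(\zeta_l)$ stays below $1$ between $\tau$ and $\tau'$.
\end{proof}

\begin{lemma}\label{lem:speed}
Every root path satisfies $|z(t)-z(0)|\le C/\log n$ for $t\le1/L$, and
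\begin{equation}\label{eq:speed}
|z(t)-z(t')|\le L\big(|t-t'|+1/n\big),\qquad t,t'\in[1/L,T].
\end{equation}
If $|z(0)|\ge L$, then $|z(t)-z(0)|\le C/\log n$ for all $t\le T$.
\end{lemma}

\begin{proof}
The proof of Lemma \ref{lem:slow}(b), applied to \eqref{eq:ODE}, gives $|z(t)-z(0)|\le Cn^{3/2}\sqrt t$. This covers $t\le n^{-4}$.

For $t_0\ge n^{-4}$ take $z_0=z(t_0)$. By Proposition \ref{prop:lower} and Lemma \ref{lem:waves}, we may apply Lemma \ref{lem:slow} to $u(\ell_0\zeta,\ell_0^2\tau)$ with $N=\log^4n$. For any $0<\ell\le\ell_0$ we obtain
\[
|z(t)-z(t_0)|\le\frac\ell n\qquad\text{if}\qquad0\le t-t_0\le\frac{c\,\ell^2}{n\log^{32}n}.
\]
Iterating with $\ell=\sqrt{t_0}$ bounds the displacement on $[n^{-4},1/L]$ by $CL^{-1/2}\log^{32}n$. Iterating with $\ell=L^{-1/2}$ gives \eqref{eq:speed}. Iterating with $\ell=L/4$ gives the last claim.
\end{proof}

\subsection{Good times}
Consider a root path with $|z(0)|\le L$, so that $|z|\le L^2$ on $[0,T]$. Call $t\in[1/L,T]$ \emph{good} if there are $\lambda\in\R$ and $V\in\C$ such that $|V|\le2L$, $V$ is real if $z(t)^\flat$ is real, and
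\begin{equation}\label{eq:good}
\big|\Re(pV-p^2/2)-\lambda\big|\le n^{-1/300}\qquad\text{for all }p\in\cP_n(z(t)^\flat,t).
\end{equation}

\begin{lemma}\label{lem:good}
The times that are not good can be covered by $Cn^{1/20}$ intervals of length $n^{-1/10}$.
\end{lemma}

\begin{proof}
Let $y$ be either of the paths $|\Re z|+\ii|\Im z|$ and $|\Re z|$. Both lie in $Q$ and satisfy \eqref{eq:speed}. By symmetry it suffices to prove \eqref{eq:good} for $\cP_n(y(t),t)$ outside such a set of times, with $V$ real for the second path. Note that for real $V$ the inequality is unchanged when $p$ is conjugated.

Put $\omega=n^{-1/100}$ and cut $[0,1]$ into $O(1/\omega)$ cells of length at most $\omega$. For each quadruple of cells, with repetitions allowed, let $E$ be the set of times $t$ at which all four cells contain an index active at $(y(t),t)$. Discard $t\in E$ if there is no $t'\in E$ with $n^{-1/10}\le|t'-t|\le\omega$. In a time interval of length $\omega$, the times discarded from one set $E$ have diameter at most $n^{-1/10}$. So all discarded times lie in $C\omega^{-5}$ intervals of that length.

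Suppose $t$ was never discarded. Take four indices active at $(y(t),t)$ and a corresponding time $t'$, and put
\[
V=\frac{y(t')-y(t)}{t'-t},\qquad\lambda=\frac{W_n(y(t'),t')-W_n(y(t),t)}{t'-t}.
\]
Then $|V|\le2L$, and $V$ is real for the second path. Let $\alpha$ be one of the four indices, and let $\alpha'$ be an index in the same cell that is active at $(y(t'),t')$. Up to $n^{-1/5}$, the increment of $W_n$ is at least that of $h(\alpha,\cdot,\cdot)$ and at most that of $h(\alpha',\cdot,\cdot)$. By \eqref{eq:dh} and \eqref{eq:holder}, both of these increments equal
\[
(t'-t)\big(\Re(pV-p^2/2)+O(\omega^{1/2}L^C)\big),\qquad p=p_\alpha(y(t),t).
\]
So \eqref{eq:good} holds for these four indices. Each active index imposes a convex condition on $(V,\lambda)\in\R^3$, and Helly's theorem gives a pair that works for all of them.
\end{proof}

\subsection{Three waves cannot trap a zero}
The next proof uses the standard flat model of a meromorphic differential with simple poles; see for instance \cite{Bo}.

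\begin{lemma}\label{lem:three}
Let $\Lambda\ge10$, and let $c_1,c_2,c_3\in\C$ satisfy
\[
c_1+c_2+c_3=0,\qquad c_1/c_2\notin\R,\qquad|c_j|\le\Lambda,\qquad|\Re c_j|\ge1/\Lambda.
\]
Let $X_1,X_2,X_3:[0,\tau_1]\to\C\setminus\{0\}$ be continuous with sum zero. Suppose that, for continuous branches of the logarithms,
\begin{equation}\label{eq:clock}
\Big|\sum_jc_j\log X_j(\tau)-\tau-\mathrm{const}\Big|\le1/\Lambda .
\end{equation}
If all ratios $|X_j/X_k|$ are at most $10$ at both endpoints, then $\tau_1\le C\Lambda^4$.
\end{lemma}

\begin{proof}
The point $[X_1:X_2:X_3]$ moves on the thrice punctured sphere
\[
\Sigma=\{X_1+X_2+X_3=0,\ X_1X_2X_3\ne0\}\subset\mathbb{CP}^2.
\]
The form $dF=\sum c_j\,dX_j/X_j$ on $\Sigma$ has simple poles with residues $c_j$ at the punctures. Its only zero is $o=[c_1:c_2:c_3]$.

The vectors $-2\pi\ii c_j$, in a suitable cyclic order, are the sides of a positively oriented triangle $\Delta$ in the $F$-plane. Attach a perpendicular half-strip to the outside of each side, and glue its two infinite edges by translation to form a cylinder. The three vertices become one point of angle $4\pi$. The coordinate $e^{F/c_j}$ fills in the end of the $j$-th cylinder, where $dF$ acquires a simple pole of residue $c_j$. The resulting compact surface has Euler characteristic $1-3+4=2$. A form with three simple poles on a sphere is determined up to isomorphism by its residues. So this surface is a model of $(\Sigma,dF)$, and its vertex is $o$.

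Let $\rho$ be the distance to $\Delta$ in the metric $|dF|$. Each endpoint of our path can be joined to $o$ by a curve along which every $\log(X_j/X_k)$ has variation $O(\log\Lambda)$. Hence $\rho\le C\Lambda^2$ at the endpoints. While the path is in the $j$-th cylinder, \eqref{eq:clock} gives
\[
|\rho(\tau')-\rho(\tau)-s_j(\tau'-\tau)|\le2/\Lambda,\qquad s_j=-\Re c_j/|c_j|,\qquad|s_j|\ge\Lambda^{-2}.
\]
This proves the lemma if the path misses $\Delta$. Otherwise it bounds the times before the first visit and after the last visit to $\Delta$ by $C\Lambda^4$. It also shows that $\rho\le2/\Lambda$ between these visits: compare with the beginning of the current excursion if $s_j<0$, and with its end if $s_j>0$.

Project this middle part of the path onto $\Delta$ along the cylinders. The projected path satisfies $|F-\tau-\mathrm{const}|\le3/\Lambda$. It cannot cross the triangle from one vertex to a different one, because that would change $\Im F$ by $2\pi|\Re c_j|>6/\Lambda$. Hence $F$ takes the same value at all visits to $o$, and its oscillation is at most twice the diameter of the triangle. So the middle part lasts at most $C\Lambda$.
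\end{proof}

\subsection{The mean velocity of a zero}

\begin{proposition}\label{prop:velocity}
For every $\eps>0$ the following holds for large $n$. If $z$ is a root path with $|z(0)|\le L$ and $t\le T-1$ is good, then there is $s\in[n^{-1},n^{-1/2}]$ with
\[
\dist\Big(\frac{z(t+s)-z(t)}s,\ \conv\cP_n(z(t)^\flat,t)\Big)\le\eps .
\]
\end{proposition}

\begin{proof}
Suppose there is a counterexample $(z,t)$ for each $n$ in an infinite set. In this proof all limits, and all statements for large $n$, refer to a fixed free ultrafilter on that set. Call a sequence $x=(x_n)$ \emph{tame} if $\lim\log|x_n|/\log n\le0$, and \emph{negligible} if this limit is negative. A tame sequence that is not negligible has a tame inverse. So the tame real sequences modulo the negligible ones form an ordered field $\K$, a variant of Robinson's asymptotic field \cite{LR}. The quantities $L$, $t$, $1/t$, $z(t)$, $V$ and the elements of $\cP_n=\cP_n(z(t)^\flat,t)$ are tame.

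\emph{Step 1: at most four frequencies.} The sequences $p\in\cP_n$ define a set of points in $\K^2$. We claim that there are at most four points and that no three are collinear. Moreover, if there are four, then $V$ is the midpoint of two of them.

We may assume $z(t)^\flat\in Q$. Use the coordinates $a+\ii b=z(t)^\flat-2tp=S$, and let $(a_0,b_0)$ correspond to $V$. Since $\Im S^2$ does not depend on $\alpha$, and by \eqref{eq:good}, our points satisfy
\[
ab=e_1,\qquad(a-a_0)^2-(b-b_0)^2=e_2,\qquad a\ge0,
\]
for some $e_1,e_2\in\K$. If $e_1\ne0$, the values of $a$ are distinct positive roots of a monic quartic with constant term $-e_1^2$. So there are at most three points, and a line meets the hyperbola $ab=e_1$ at most twice.

If $e_1=0$, the points lie on the two axes, with at most two on each. Hence no three are collinear. If there are four, they are $(a_1,0),(a_2,0),(0,b_1),(0,b_2)$ with nonzero $a_j,b_j$, and Vieta's formula gives $a_1a_2=-b_1b_2$. Then some $b_j$ is negative, which is possible only if $z(t)^\flat$ is real. In that case $V$ is real, so $b_0=0$, while $a_0=(a_1+a_2)/2$. This proves the claim.

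Choose representatives $p_1,\dots,p_m\in\cP_n$ and write $v_{jk}=(p_j+p_k)/2$. Taking for each $n$ a point of $\cP_n$ farthest from $\{p_1,\dots,p_m\}$, we see that this largest distance is negligible.

\emph{Step 2: splitting the polynomial.} Consider $u$ with base point $(z(t),t)$. By Lemma \ref{lem:waves} there is $\omega=n^{-c}$ such that the disjoint disks $\{|p-p_j|\le\omega\}$ carry all of $|\sigma|$ except for mass $e^{-\sqrt n}$. The $j$-th disk contributes to $u$ the term
\[
e^{p_j\zeta-p_j^2\tau/2}B_j(\zeta-p_j\tau,\tau),
\]
where $B_j$ is of the form \eqref{eq:waves} with frequencies in $\{|p|\le\omega\}$. Let $N_j\in[2,\infty]$ be the least number such that $|B_j|\ge e^{-N_j}$ somewhere in $\{|\zeta|\le\omega^{-1}\}\times[-\omega^{-2},\omega^{-2}]$. By Proposition \ref{prop:lower}, at least one $N_j$ is tame. We keep the terms with tame $N_j$, number them $1,\dots,m$ again, and regard the rest of $u$ as a remainder.

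Choose $R=n^{c'}$ with $c'>0$ so small that $R^{10}$ is less than $1/\omega$, $n^{1/300}$ and every $N_j$ that is not tame. We also require that $R|V-v_{jk}|\le1$ whenever $V-v_{jk}$ is negligible. For $0\le\tau\le\tau'\le R$ put
\begin{gather*}
\zeta(\tau)=n\big(z(t+\tau/n)-z(t)\big),\\
\mathcal E(\tau,\tau')=\dist\big(\zeta(\tau')-\zeta(\tau),\,(\tau'-\tau)\conv\cP_n\big).
\end{gather*}
We shall prove $\mathcal E(0,R)\le R^{3/4}n^{o(1)}$, which gives a contradiction with $s=R/n$. By \eqref{eq:speed}, $|\zeta(\tau')-\zeta(\tau)|\le L(\tau'-\tau+1)$. In particular, the remainder is at most $e^{-R^3}$ along the path.

The function $\mathcal E$ is subadditive under concatenation of intervals. This gives the following \emph{gluing rule}. Let $E_1,\dots,E_k$ be closed subsets of a compact interval. Suppose that $\mathcal E(\tau,\tau')\le M$ whenever $\tau,\tau'$ lie in the same $E_i$, and whenever $(\tau,\tau')$ misses all $E_i$. Then $\mathcal E\le(2k+1)M$ on that interval. To see this, go to the first point of $\bigcup E_i$, jump to the last point of a set containing it, and repeat with the remaining sets.

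\emph{Step 3: freezing the amplitudes.} Apply Lemma \ref{lem:slow} to $B_j(\zeta/\omega,\tau/\omega^2)$. The function $B_j(\cdot,0)$ has a tame number of zeros $\zeta_{j,l}$ in $\{|\zeta|\le5/\omega\}$. By part (b) and the argument principle, for $\tau\in[0,R]$ every zero of $B_j(\cdot,\tau)$ in $\{|\zeta|\le1/\omega\}$ is within $R^{1/2}n^{o(1)}$ of one of them. Let
\[
E_{j,l}=\{\tau\in[0,R]:|\zeta(\tau)-p_j\tau-\zeta_{j,l}|\le R^{3/4}\}.
\]
For two times in $E_{j,l}$ we have $\mathcal E\le2R^{3/4}$. By the gluing rule and subadditivity, it suffices to show that $\mathcal E$ is tame on any interval $I=I_n$ of length at most $R^{1/4}$ whose interior misses these sets.

On $I$, the point $\zeta(\tau)-p_j\tau$ stays in a disk of radius $R^{1/4}n^{o(1)}$. At all times in $[0,R]$ this disk is at distance at least $R^{3/4}/2$ from the zeros of $B_j$. On it, Lemma \ref{lem:slow}(a) and the heat equation give
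\[
\log|B_j|\ge-n^{o(1)},\qquad|\partial_\zeta\log B_j|+|\partial_\tau\log B_j|\le R^{-3/4}n^{o(1)}.
\]
Let $X_j(\tau)$ be the $j$-th term of $u(\zeta(\tau),\tau)$. Then $|X_j|\ge e^{-R^2}$, so we may absorb the remainder into $X_1$. We obtain continuous functions on $I$ with
\begin{equation}\label{eq:X}
\sum_{j=1}^mX_j=0,\qquad\log X_j(\tau)=p_j\zeta(\tau)-\tfrac12p_j^2\tau+\mathrm{const}_j+O(R^{-1/3}).
\end{equation}

\emph{Step 4: two large terms.} For each set of three indices, consider the closed set of times in $I$ at which all three $|X_j|$ are at least $\frac1{10}\max_k|X_k|$. We apply the gluing rule to these at most four sets. Write $\delta\tau=\tau'-\tau$ and $\delta\zeta=\zeta(\tau')-\zeta(\tau)$.

Suppose that $(\tau,\tau')$ misses these sets. Then all but two terms are smaller than a tenth of the largest. The two large terms $X_j,X_k$ satisfy $|1+X_j/X_k|\le1/4$, and by continuity they are the same throughout. So $\log X_j-\log X_k$ has bounded oscillation, and \eqref{eq:X} gives
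\[
(p_j-p_k)(\delta\zeta-v_{jk}\,\delta\tau)=O(1).
\]
Hence $\mathcal E(\tau,\tau')$ is tame.

\emph{Step 5: three large terms.} Suppose that $\tau,\tau'$ lie in the same set, say the one for $\{1,2,3\}$. Taking real parts in \eqref{eq:X} and using \eqref{eq:good}, we get
\[
\Re\big[(p_j-p_k)(\delta\zeta-V\delta\tau)\big]=O(1),\qquad j,k\le3 .
\]
The three points are not collinear over $\K$, so $\delta\zeta-V\delta\tau$ is tame. If some $V-v_{jk}$ with $j,k\le m$ is negligible, it follows that $\mathcal E(\tau,\tau')$ is tame.

Otherwise $m=3$ by Step 1. For $\{j,k,l\}=\{1,2,3\}$ put
\[
c_j=\frac{-2}{(p_j-p_k)(p_j-p_l)},\quad\text{so that}\quad\sum c_j=\sum c_jp_j=0,\quad\sum c_jp_j^2=-2 .
\]
The $c_j$ are tame, and $c_1/c_2\notin\R$. We claim that $\Re c_j$ is not negligible. If it were, then $\Re[(p_j-p_k)(p_j-p_l)]=0$ in $\K$, so $\Re(p-v_{kl})^2$ would take the same value at $p_1,p_2,p_3$. So does $\Re(p-V)^2$, and non-collinearity would force $V=v_{kl}$ in $\K^2$. This proves the claim.

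By \eqref{eq:X}, $\sum c_j\log X_j-\tau$ is constant up to a negligible error. Thus Lemma \ref{lem:three} applies with a tame $\Lambda$. It shows that $\delta\tau$ is tame, and hence so is $\mathcal E(\tau,\tau')$.
\end{proof}

\subsection{Passage to the limit}
Let $z_n\in\mathcal Z_n$ along a subsequence. We show that along a further subsequence the distance from $z_n$ to $\mathcal G$ on $[0,T-1]$ tends to zero. Characteristics that start far away move by $o(1)$, by \eqref{eq:dh}. So Lemma \ref{lem:speed} settles the case $|z_n(0)|\ge L$.

Otherwise construct times $1/L=s_0<s_1<\cdots$ as follows. From a good time take the step given by Proposition \ref{prop:velocity}, with $\eps=\eps_n\to0$ slowly. From any other time take a step of length $1/n$. By Lemma \ref{lem:good} and \eqref{eq:speed}, the steps of the second kind have total length $O(n^{-1/20})$ and total displacement $o(1)$. Together with Lemma \ref{lem:speed} this gives, uniformly on $[0,T-1]$,
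\[
z_n(t)=z_n(0)+\int_0^tv_n(s)\,ds+o(1).
\]
Here $v_n=0$ on $[0,s_0)$, and on $[s_i,s_{i+1})$ it is a constant in $\conv\cP_n(z_n(s_i)^\flat,s_i)$. In particular $|v_n(s)|\le2s^{-1/2}$.

If $|z_n(0)|\to\infty$, then $v_n\to0$ uniformly by \eqref{eq:dh}, and we are done. Otherwise, along a subsequence, $z_n\to\gamma$ uniformly and $v_n\to\dot\gamma$ weakly in $L^1$. By \eqref{eq:limit}, $\dist(v_n(s),\conv\cP(\gamma(s),s))\to0$ for every $s>0$. By Mazur's lemma $\gamma$ is a characteristic, and it can be extended to $[0,\infty)$. This proves \eqref{eq:main}.

Finally, fix $t>0$. By Lemma \ref{lem:waves} and \eqref{eq:limit}, the subharmonic functions $\frac1n\log|P_n(\cdot\,;t)|$ are at most $U_t+g(1)+o(1)$, locally uniformly. By Proposition \ref{prop:lower} and Lemma \ref{lem:slow}(a), they attain this bound up to $o(1)$ within distance $O(1/n)$ of any given point. By Hartogs' lemma \cite[Theorem 4.1.9]{Ho}, they converge to $U_t+g(1)$ in $L^1_{\mathrm{loc}}$. Taking Laplacians proves the last assertion, because $d_n/n\to1$ and $\nu_t$ is a probability measure.\qed

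\section{Proofs: Properties of the characteristics}\label{sec:char}

\subsection{Singularities are compressive}
Write $\alpha_-=\min A$ and $\alpha_+=\max A$. Let $\alpha\in A(z,t)$ and $w=w_\alpha(z,t)\ne0$. Since $\partial_\alpha h=\log|w|$ and $g$ is concave, the first-order condition for a maximum says that
\begin{equation}\label{eq:first}
\alpha\in A(w,0).
\end{equation}

For $\alpha\ne\beta$ and $t>0$, the two numbers $(S_\alpha\pm S_\beta)^2$ have a positive product, so their real parts have the same sign. Their sum is $4z^2-8t(\alpha+\beta)$. Therefore
\begin{equation}\label{eq:sign}
\operatorname{sgn}\Re(p_\alpha-p_\beta)^2=\operatorname{sgn}\Re(S_\alpha+S_\beta)^2=\operatorname{sgn}\big(\Re z^2-2t(\alpha+\beta)\big).
\end{equation}

\begin{lemma}\label{lem:compress}
Let $t>0$.
\begin{enumerate}[(a)]
\item Distinct $\alpha,\beta\in A(z,t)$ satisfy $\Re z^2<2t(\alpha+\beta)$. Distinct $p,p'\in\cP(z,t)$ satisfy $\Re(p-p')^2<0$.
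\item If $\alpha\in A(z,t)$ and $w\ne0$, $p$ are associated values, then $A(w+sp,s)=\{\alpha\}$ for $0<s<t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\alpha,w,p$ as in (b), put $z_s=w+sp$, and let $\beta\ne\alpha$. The values $w_\alpha$ and $p_\alpha$ are constant along this segment. The function $D(s)=f(\alpha,z_s,s)-f(\beta,z_s,s)$ satisfies $D(t)\ge0$, and $D(0)\ge0$ by \eqref{eq:first}. By \eqref{eq:dh}, $D'=\frac12\Re(p-p_\beta)^2$. By \eqref{eq:sign}, this has the sign of
\begin{equation}\label{eq:chi}
\chi(s)=\frac{\Re z_s^2}s-2(\alpha+\beta)=\Re(w^2)\Big(\frac1s+\frac{s\alpha^2}{|w|^4}\Big)-2\beta .
\end{equation}
The bracket is strictly decreasing on $(0,t]$, because $t\alpha\le|w|^2$. So for $\beta>0$ the function $\chi$ is either negative throughout or strictly decreasing. Hence $D>0$ on $(0,t)$, and $D(t)=0$ forces $\chi(t)<0$.

Taking $\beta$ to be the larger of two maximizers gives the first claim of (a) for $z\ne0$; for $z=0$ it is trivial. The second claim follows from \eqref{eq:sign}, and is obvious for two conjugate values. For (b) only $\beta=0$ remains. Then $D$ is affine. If it vanished in $(0,t)$, we would have $0\in A(z,t)$ and $\Re p^2=0$, contrary to (a).
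\end{proof}

By \eqref{eq:kappa}, $|\Re p|\le|\Re z|/(2t)$ and $\Im z\cdot\Im p\le0$. So at positive times a characteristic cannot leave either axis, nor a closed quadrant. By symmetry we may work in $Q$.

\begin{proof}[Proof of Theorem \ref{thm:unique}\textup{(a)}]
Put
\[
D_\beta(t)=\max f(\cdot,\gamma(t),t)-f(\beta,\gamma(t),t)\ge0.
\]
At almost every $t$, both $\gamma$ and the maximum are differentiable, and $v=\dot\gamma(t)\in\conv\cP$. Moreover $v$ is real if $\gamma(t)$ is real. At such a time,
\begin{equation}\label{eq:along}
\frac d{dt}f(\beta,\gamma(t),t)=\tfrac12\Re v^2-\tfrac12\Re(p_\beta-v)^2\qquad\text{for all }\beta .
\end{equation}
Since $\dot D_\beta=0$ for $\beta\in A$, the quantity $\Re(p-v)^2$ has a constant value $q$ on $\cP$. If $v\in\cP$, then $q=0$, and $\cP=\{v\}$ by Lemma \ref{lem:compress}(a). Otherwise write $v=\sum\lambda_jp_j$ as a convex combination of points of $\cP$. Then
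\[
2q=\sum_{j,k}\lambda_j\lambda_k\Re(p_j-p_k)^2<0.
\]
Each branch of the hyperbola $\Re(p-v)^2=q$ is a graph with slope in $(-1,1)$. By Lemma \ref{lem:compress}(a) it contains at most one point of $\cP$. So $\cP$ consists of two points on a line through the center $v$, and $v$ is their midpoint.
\end{proof}

\subsection{Regular points}
Call an index $a$ \emph{stable} at $(z,t)$, $t>0$, if $\Re z^2>0$, $\Re S_a^2\ge0$ and $S_a\ne0$. Then $h$ is smooth near $(a,z,t)$. For $z\in Q$ we have $\arg z<\pi/4$ and $\arg S_a\le\pi/4$, and therefore
\[
\partial_\alpha^2h=-\Re\frac t{wS}=-\Re\frac{2t}{zS+S^2}<0 .
\]
Thus $f$ is strongly concave on a neighborhood $J$ of $a$. Its maximizer over $J$ is unique and is a Lipschitz function of the nearby points $(z,t)$.

Call $(z,t)$ \emph{regular} if $\alpha_+(z,t)$ is stable. By Lemma \ref{lem:compress}(a), this index is then the only maximizer. So near a regular point $\cP$ is a single-valued Lipschitz vector field. Its integral curves are the lines $w+tp$ with $\alpha$ constant, since the first-order condition \eqref{eq:first} persists along these lines.

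In the region $\Omega=\{(z,t):\Re z^2>4t>0\}$ every index is stable, so $f$ is strictly concave on $[0,1]$. If $\Re w^2>0$, a characteristic starting at $w$ lies in $\Omega$ for small $t$. The initial pieces of such characteristics are therefore exactly the lines $w+t\alpha/w$ with $\alpha\in A(w,0)$.

To finish the proof of Theorem \ref{thm:unique}, it remains to prove local forward uniqueness from $(z_0,t_0)$, $z_0\in Q$, in two situations: $t_0>0$, or $t_0=0$ and $\Re z_0^2<0$.

\subsection{Uniqueness on the real axis}\label{sec:real}
A characteristic at $0$ stays there. Let $z_0>0$, and consider the relatively closed set
\[
O=\{(x,t):x,t>0,\ x^2\le4t\alpha_+(x,t)\}.
\]
All other points $(x,t)$ with $x,t>0$ are regular.

A characteristic cannot leave $O$. Indeed, suppose it is in $O$ at time $t_1$ and outside $O$ on $(t_1,t_2]$. On that interval it is a line $w+tp$ with a fixed index $\alpha$ and real $w$. By Lemma \ref{lem:compress}(b), $\alpha$ is the only maximizer at time $t_1$. But $\gamma(t_1)^2-4t_1\alpha=(w-t_1p)^2>0$, a contradiction.

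In $O$ the set $\cP$ is invariant under conjugation and contains a point with real part $x/(2t)$. It contains at most one real point, by Lemma \ref{lem:compress}(a). So Theorem \ref{thm:unique}(a) gives $\dot\gamma=\gamma/(2t)$ almost everywhere. The only characteristic from $(z_0,t_0)\in O$ is therefore $z_0\sqrt{t/t_0}$.

\subsection{Uniqueness off the real axis}
Let $\Im z_0>0$, so that $h$ is smooth near $[0,1]\times\{(z_0,t_0)\}$. Put
\[
A_0=A(z_0,t_0),\qquad\vartheta(\alpha,\beta)=\arg(S_\alpha+S_\beta)-\pi/4.
\]
Then $\vartheta$ has the sign of $2t(\alpha+\beta)-\Re z^2$. It is positive on pairs of distinct elements of $A_0$, and on all pairs if $t_0=0$.

Let $\gamma,\tilde\gamma$ be characteristics from $(z_0,t_0)$, considered on $[t_0,t_0+\delta]$ with $\delta$ small. Write $\alpha_\pm(t)$ and $\tilde\alpha_\pm(t)$ for the extreme maximizers along them, and let $M=\max|\gamma-\tilde\gamma|$. All maximizers are close to $A_0$. We have $\dot\gamma=(p_{\alpha_-}+p_{\alpha_+})/2$ and $p_\beta-p_\alpha=2(\beta-\alpha)/(S_\beta+S_\alpha)$. So \eqref{eq:along} gives, for almost every $t$ and all $\beta$,
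\begin{equation}\label{eq:phi}
\begin{gathered}
\phi_t(\beta):=-\dot D_\beta=(\beta-\alpha_-)(\beta-\alpha_+)K(\beta),\\
K(\beta)=-\Re\frac2{(S_\beta+S_{\alpha_-})(S_\beta+S_{\alpha_+})}.
\end{gathered}
\end{equation}
The sign of $K(\beta)$ is that of $\vartheta(\beta,\alpha_-)+\vartheta(\beta,\alpha_+)$. We use two principles.

\emph{Sticking.} Let $I$ be a closed set of indices containing a maximizer at time $t_1$. Suppose that $\phi_t\ge0$ on $I$ at almost every time when $I$ contains no maximizer. Then $I$ contains a maximizer at all later times, because $\min_ID_\beta$ cannot increase while it is positive.

\emph{Time shift.} Suppose that $M>0$ and that $\alpha_+,\tilde\alpha_+$ are nondecreasing with values in an interval $J$. Suppose also that, for $s=CM$,
\begin{equation}\label{eq:shift}
\tilde\alpha_+(t+s)\ge\alpha_+(t),\qquad\alpha_+(t+s)\ge\tilde\alpha_+(t),\qquad t_0\le t\le t_0+\delta-s .
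\end{equation}
Extend both functions by the constant $\max J$ and integrate to get $\int|\alpha_+-\tilde\alpha_+|\,dt\le2s|J|$. The mirror statement holds for $\alpha_-$. Now
\[
|\dot\gamma-\dot{\tilde\gamma}|\le C\big(M+|\alpha_+-\tilde\alpha_+|+|\alpha_--\tilde\alpha_-|\big).
\]
So if both statements apply, then $M\le C(\delta+|J|)M$. The constants below stay bounded as $J$ and $\delta$ shrink, so this is a contradiction. The same conclusion holds if the hypothesis on $\alpha_-$ is replaced by $|\alpha_--\tilde\alpha_-|\le CM$. This comparison is in the spirit of Bressan's theorem on vector fields of bounded directional variation \cite{Br}.

To verify \eqref{eq:shift} we use the smooth function
\begin{align*}
\psi(\beta)&=f(\beta,\tilde\gamma(t+s),t+s)-f(\beta,\gamma(t),t)\\
&=h(\beta,\tilde\gamma(t),t)-h(\beta,\gamma(t),t)+\int_t^{t+s}\tilde\phi_r(\beta)\,dr+\mathrm{const}.
\end{align*}
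The difference of the two $h$-terms has $C^2$-norm $O(M)$. By the definition of the maximizers,
\begin{equation}\label{eq:compare}
\psi(\tilde\beta)\ge\psi(\beta)\quad\text{for }\tilde\beta\in A(\tilde\gamma(t+s),t+s),\ \beta\in A(\gamma(t),t).
\end{equation}

\smallskip
\emph{Case 1: $a=\min A_0<b=\max A_0$.} Let $J_-$ and $J_+$ be small closed intervals around $a$ and $b$ in $[0,1]$. Since $\vartheta(b,\cdot)>0$ on $A_0$, we have $K\ge c$ on $J_+$. Sticking with $I=J_+\cap[\alpha_+(t_1),1]$, first for $t_1=t_0$, shows that $\alpha_+$ stays in $J_+$ and is nondecreasing. Then \eqref{eq:phi} gives $\tilde\phi_r'\ge c$ on $J_+$. So $\psi$ is strictly increasing on $J_+$ if $s=CM$ with $C$ large. Now \eqref{eq:compare} and the symmetry between $\gamma$ and $\tilde\gamma$ give \eqref{eq:shift}.

If $\vartheta(a,a)\ge0$, then $\vartheta(a,\cdot)\ge0$ on $A_0$ and $\vartheta(a,b)>0$. Since $\alpha_+\in J_+$, we get $K\ge c$ on $J_-$, and the mirror argument applies to $\alpha_-$.

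If $\vartheta(a,a)<0$, then $a$ is stable and hence isolated in $A_0$. At a time when $J_-$ contains no maximizer, both $\alpha_\pm$ are close to $A_0\setminus\{a\}$, so $K>0$ on $J_-$. By sticking, $J_-$ always contains a maximizer. Thus $\alpha_-$ is the maximizer over $J_-$, which is Lipschitz in $(z,t)$. Hence $|\alpha_--\tilde\alpha_-|\le CM$.

\smallskip
\emph{Case 2: $A_0=\{a\}$ and $\vartheta(a,a)>0$.} On a small interval $J$ around $a$ we have $K\ge c$ and $\phi_t''\ge c$. By sticking, $\alpha_+$ is nondecreasing and $\alpha_-$ is nonincreasing. For $s=CM$ the function $\psi$ is strictly convex on $J$.

Suppose that $\beta=\tilde\alpha_+(t+s)<\alpha_+(t)$. We have $\alpha_-(t)\le a\le\beta$, and $\psi(\beta)\ge\psi(\alpha_\pm(t))$ by \eqref{eq:compare}. Strict convexity forces $\alpha_-(t)=a=\beta$. Then $\alpha_-=a$ on $[t_0,t]$ and $\tilde\alpha_+=a$ on $[t_0,t+s]$. By \eqref{eq:phi}, $\phi_r'(a)\le0$ and $\tilde\phi_r'(a)\ge0$ on these respective intervals. Since the two curves start at the same point,
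\[
\psi'(a)=\int_{t_0}^{t+s}\tilde\phi_r'(a)\,dr-\int_{t_0}^t\phi_r'(a)\,dr\ge0 .
\]
Hence $\psi(\alpha_+(t))>\psi(\beta)$, a contradiction. This proves \eqref{eq:shift}, and the mirror argument handles $\alpha_-$.

\smallskip
\emph{Case 3: $A_0=\{a\}$ and $\vartheta(a,a)\le0$.} Here $t_0>0$ and $\Re z_0^2\ge4t_0a$. The point is regular unless $a=0$ and $z_0^2=\ii|z_0|^2$, which we now assume. By \eqref{eq:first}, $g'(0)+\log|z_0|\le0$. If the inequality is strict, then $A=\{0\}$ nearby and $\gamma$ is constant. So assume equality.

By the cases already treated, $\alpha_+$ does not drop immediately after a time at which it is positive. Being upper semicontinuous, it is nondecreasing. Hence $|\gamma(t)-z_0|\le C\delta\alpha_+(t)$. For small $\alpha$,
\[
\partial_\alpha\vartheta(0,\alpha)=\partial_\alpha\arg w_\alpha=-\Im\frac t{wS}\ge c .
\]
So $\vartheta(0,\alpha_-)+\vartheta(0,\alpha_+)\ge(c-C\delta)\alpha_+\ge0$. By \eqref{eq:phi}, $D_0\equiv0$. Thus $\alpha_-\equiv0$ and $\dot\gamma=p_{\alpha_+}/2$.

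Fix $t$. Put $G(\beta)=(f(\beta,\gamma(t),t)-g(0))/\beta$, extended continuously to $\beta=0$, and define $\tilde G$ likewise. Then $G\le0$ and $G(\alpha_+)=0$; when $\alpha_+=0$, the latter holds because $\gamma(t)=z_0$. So the function
\[
\Psi(\beta)=\tilde G(\beta)-G(\beta)=\Re\int_{\gamma(t)}^{\tilde\gamma(t)}\frac{dz}{w_\beta(z,t)}
\]
satisfies $\Psi(\tilde\alpha_+)\ge0\ge\Psi(\alpha_+)$. Write $\tilde\gamma-\gamma=z_0\eta$. As $\delta\to0$, uniformly for $\beta$ between $\alpha_+$ and $\tilde\alpha_+$,
\[
\Psi=\Re\eta+o(|\eta|),\qquad\Psi'=t_0|z_0|^{-2}\Im\eta+o(|\eta|).
\]
Since $\Psi$ has a zero there, $\Re\eta=o(|\eta|)$, and consequently $(\tilde\alpha_+-\alpha_+)\Im\eta\ge0$. On the other hand,
\[
\dot\eta=\frac{\tilde\alpha_+-\alpha_+}{2|z_0|^2}\,(-\ii+o(1))+O(|\eta|).
\]
It follows that $\frac d{dt}|\eta|^2\le C|\eta|^2$, so $\eta\equiv0$. This completes the proof of Theorem \ref{thm:unique}.\qed

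\subsection{Proof of Theorem \ref{thm:paths}}
(a) By Theorem \ref{thm:main} and the compactness of bounded families of characteristics, the empirical measures are tight. Any limit $\Pi$ is carried by $\mathcal G$ and has marginals $\nu_t$ for $t>0$. Since $U_t\to U_0$ off the origin as $t\downarrow0$, its initial marginal is $\nu_0$. We show that these properties determine $\Pi$.

The set $\{\Re w^2=0\}$ is $\nu_0$-null. On the event $\{\Re\gamma(0)^2<0\}$ a characteristic is determined by its starting point. So on this event $\Pi$ agrees with the law of $\Gamma$, by \eqref{eq:label}.

Put $\Omega_t=\{z:\Re z^2>4t\}$. If $z=w+tp\in\Omega_t$, then \eqref{eq:chi} shows that $\Re w^2>0$ and $w+sp\in\Omega_s$ for $0<s\le t$. All these points are regular, so a characteristic with $\gamma(t)=z$ coincides with this line on $[0,t]$. Thus the events $\{\gamma(t)\in\Omega_t\}$ increase to $\{\Re\gamma(0)^2>0\}$ as $t\downarrow0$, and on each of them $\gamma$ is determined by $\gamma(t)$. It remains to show that the law of $\Gamma(\alpha,\theta)(t)$ agrees with $\nu_t$ on $\Omega_t$.

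On $\Omega_t$, the maximizer $\alpha$ and the angle $\theta=\arg w_\alpha$ are locally Lipschitz functions of $z=x+\ii y$, and $p=2\partial_zU_t$. From $z=w+tp$ and $p=\alpha/w$ we get $dp\wedge dz=d\alpha\wedge dw/w$. Taking imaginary parts gives
\[
\Delta U_t\,dx\wedge dy=d\alpha\wedge d\theta\qquad\text{almost everywhere}.
\]
By \eqref{eq:first}, for almost every $(\alpha,\theta)$ the preimage of $(\alpha,\theta)$ in $\Omega_t$ is $\{\Gamma(\alpha,\theta)(t)\}\cap\Omega_t$. Since $\nu_t=\Delta U_t/(2\pi)$, the area formula finishes the proof of (a).

(b), (c) If $\nu_0$ charges no circle, then $g$ is strictly concave and $A(w,0)$ is a single point. So $\tilde T_t(w)$ is well defined by Theorem \ref{thm:unique}(c). The push-forward identities follow from (a). For the uniform statements, take any sequence of root paths. If their starting points are bounded, then by \eqref{eq:main} a subsequence converges to a characteristic, and we use the uniqueness and continuity of $\Phi$ or $\tilde T$. If the starting points tend to infinity, then both the root paths and the characteristics move by $o(1)$.

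(d) The function $g$ is affine on some interval. For $\alpha$ in that interval and $\cos2\theta>0$, the starting point $w$ of $\Gamma(\alpha,\theta)$ does not depend on $\alpha$, whereas its initial velocity $\alpha/w$ does.\qed

\subsection{Proofs of Corollaries \ref{cor:lines} and \ref{cor:LO}}
Suppose that $Y_t(w)$ is continuous on $[0,T]\times\C$, and that each curve $t\mapsto Y_t(w)$ is a characteristic starting at $w$. We claim that there are no other characteristics on $[0,T]$. Indeed, $|Y_s(w)-w|\le2\sqrt s$, so $Y_s$ is onto by Brouwer's theorem. Given $\gamma\in\mathcal G$, choose $w_s$ with $Y_s(w_s)=\gamma(s)$. Then $\gamma(t)=Y_t(w_s)$ for $t\ge s$, and $w_s\to\gamma(0)$ as $s\downarrow0$. This proves the claim. As in the previous proof, \eqref{eq:main} now gives
\[
\sup_{z\in\mathcal Z_n}\max_{t\le T}|z(t)-Y_t(z(0))|\to0.
\]

Under (A3), \cite[Theorem 3.3(c),(e)]{HHJK} states that $U_t\in C^1$ and $m_t(T_t(w))=m_0(w)$ for $0<t<t_{\mathrm{sing}}$. By \eqref{eq:touch} we may take $Y_t=T_t$. This proves Corollary \ref{cor:lines}.

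For Corollary \ref{cor:LO}, note that \eqref{eq:dh} and \eqref{eq:kappa} give, for real $x$,
\[
f(a,x,t)\le g(a)+\frac a2\log(ta)-\frac a2+\frac{x^2}{4t},
\]
with equality if $x^2\le4ta$. The right side is concave in $a$, with derivative $\frac12\log(ta^{1-2\beta})$. For $t=t(w)$ it is maximal at $a=\alpha(w)$, and for $x=2\Re w$ equality holds there. Hence $\alpha(w)\in A(2\Re w,t(w))$. By Lemma \ref{lem:compress}(b), $\tilde T_t(w)$ is a characteristic up to time $t(w)$. By Section \ref{sec:real} it remains one afterwards. So we may take $Y_t=\tilde T_t$.\qed

\end{document}
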